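\documentclass[11pt, reqno]{amsart}
\usepackage{fullpage}
\usepackage{enumitem,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage{mathpazo}

\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=8.5mm}

\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\newtheorem{coralpha}[teoalpha]{Corollary}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{cor}[pro]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[pro]{Remark}

\newcommand{\proj}{\mathbb P}
\newcommand{\aff}{\mathbb A}
\newcommand{\rat}{\mathbb Q}
\newcommand{\integ}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\hK}{\widehat K}
\newcommand{\hE}{\widehat E}
\DeclareMathOperator{\chow}{CH}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\A}{A}
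\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\coker}{coker}

\title{The Fermat cubic threefold is retract rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The intermediate Jacobian prevents a smooth cubic threefold from being rational. We show that the Fermat cubic threefold is nonetheless a rational retract of its ambient projective space, over $\rat$ and over every field of characteristic different from $2$ and $3$. The same holds for the Fermat cubics of higher dimension, for the almost diagonal complex cubics of Colliot-Th\'el\`ene, and for every smooth complex cubic whose equation is a sum of at least four forms in separate variables. As a consequence, a single rational parametrization produces all rational points of $x_0^3+\dots+x_4^3=0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, and let $X/k$ be a smooth projective geometrically integral variety. Following Saltman \cite{Sal84}, one calls $X$ \emph{retract rational} if the identity of some dense open subset of $X$ factors through an open subset of a projective space over $k$. There are implications
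\[
\text{rational}\ \Longrightarrow\ \text{stably rational}\ \Longrightarrow\ \text{retract rational}\ \Longrightarrow\ \text{universally $\chow_0$-trivial}.
\]

For threefolds, the classical obstruction to the first property is the intermediate Jacobian. Clemens and Griffiths \cite{CG72} used it to show that no smooth complex cubic threefold is rational, and Murre \cite{Mur73} did the same in every characteristic other than $2$. Over a nonclosed field, torsors under the intermediate Jacobian give a further obstruction, found by Hassett--Tschinkel \cite{HT21} and Benoist--Wittenberg \cite{BW23}. Achter, Casalaina-Martin and Vial \cite{ACMV25} have shown that such torsors accompany every regular homomorphism.

How close to rational can a threefold be once these invariants have shown it to be irrational? For smooth complex cubic threefolds, the following is known. Voisin \cite{Voi17} proved that such a threefold is universally $\chow_0$-trivial exactly when the minimal class of its intermediate Jacobian is algebraic. Engel, de Gaay Fortman and Schreieder \cite{EGS25} proved that this fails for the very general cubic, which is therefore not retract rational. On the other hand, Tschinkel and Zhang \cite[Thm.~1.3]{TZ26} have recently constructed some special cubic threefolds which are stably rational.

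The most familiar cubic hypersurface is the Fermat cubic
\[
x_0^3+x_1^3+\dots+x_{n+1}^3=0.
\]
It is rational when $n$ is even. Colliot-Th\'el\`ene \cite{CT17} proved that over $\mathbb C$ it is universally $\chow_0$-trivial for every $n\ge3$. His theorem covers all \emph{almost diagonal} cubics, that is, those whose equation is a sum of forms in disjoint sets of at most three variables. To our knowledge, retract rationality has remained open for the Fermat cubic in every odd dimension $n\geq 3$. We prove it here, over the prime field, as a case of the following theorem.

\begin{teoalpha}\label{T:main}
Let $k$ be a field of characteristic different from $2$ and $3$, and let $k'=k(\omega)$, where $\omega$ is a primitive cube root of unity. Let $X\subset \proj^{n+1}_k$ be a smooth cubic hypersurface of dimension $n\ge 3$ with equation
\[
f(x_1,\dots,x_r)+g(y_1,\dots,y_s)=0,\qquad r+s=n+2,\quad s\geq 1.
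\]
Suppose that
\begin{enumerate}[label=(\roman*)]
\item $f$ is invariant under an element $t\in \GL_r(k')$ with minimal polynomial $T^3-1$, for instance a cyclic permutation of three of the variables; and
\item $X$ contains a line defined over $k'$.
\end{enumerate}
Then there is a rational map $\rho\colon \proj^{n+1}_k\dashrightarrow X$ over $k$ which is defined at the generic point of $X$ and restricts to the identity of $X$. In particular, $X$ is retract rational over $k$.
\end{teoalpha}

No symmetry is required of $g$. Here are some cases to which the theorem applies.

\begin{coralpha}\label{C:examples}
In characteristic different from $2$ and $3$, the following smooth cubic hypersurfaces of dimension $n\geq3$ are retract rational:
\begin{enumerate}[label=(\alph*)]
\item the Fermat cubic, over any field;
\item over an algebraically closed or real closed field, a cubic whose equation is a sum of at least four forms in disjoint sets of variables, or the sum of a ternary form and a form in the remaining variables; in particular, any almost diagonal cubic;
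\item any diagonal cubic over a finite field, and any diagonal cubic over $\rat$ with $n\geq 12$.
\end{enumerate}
\end{coralpha}

In particular, although the equation $x_0^3+\dots+x_4^3=0$ has no birational parametrization, it has a rational parametrization in eight variables which reaches every rational point (Corollary~\ref{C:points}). We do not prove that any of these cubics is stably rational.

The retraction is obtained from weak approximation over the function field of $\proj^{n+1}$, at the valuation defined by $X$. In \S\ref{S:approx} we study the closure of the set of rational points on an arbitrary smooth cubic containing a line, over an arbitrary discretely valued field. The main point is that the residual point of \emph{every} local tangent line lies in this closure, whether or not the point of tangency does (Proposition~\ref{P:tangent}). In \S\ref{S:retract} we use the symmetry of $f$ to reach a general point of $X$ from three such residual points by drawing two chords. We end with consequences for rational points and for the torsors of \cite{ACMV25}.

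Several ingredients are old. The calculus of chords and tangents, including the identity behind Lemma~\ref{L:triangle}, is that of Manin \cite{Man86}, and Swinnerton-Dyer \cite{SD01} applied it to weak approximation on cubic surfaces over number fields. Chords through conjugate pairs of points are the basis of the usual unirationality constructions; see \cite{Kol02}. The relation between retract rationality and approximation goes back to Saltman \cite{Sal84}; see also Banecki \cite{Ban24}. Finally, as in \cite{CT17}, the underlying idea is to play a parametrization of degree $2$ against a structure of order $3$. Here this is done with points instead of zero-cycles.

\section{Approximation by chords and tangents}\label{S:approx}

Throughout this section, $k$ is a field of characteristic different from $2$ and $3$, and $X\subset\proj(V)$ is a smooth cubic hypersurface over $k$ of dimension $n\geq 3$ which contains a line $\ell$ defined over $k$. Let $C$ be a cubic form defining $X$. We also write $C(u,v,w)$ for the symmetric trilinear form with $C(v,v,v)=C(v)$, and we use the same letter for a point and for a vector representing it. The embedded tangent hyperplane $T_PX$ at a point $P$ is the zero locus of $C(P,P,\cdot)$.

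\subsection{Chords and a double cover}

Let $P$ and $Q$ be distinct points of $X$ which span a line not contained in $X$. We then say that $P\circ Q$ is \emph{defined}, and let it be the third point of intersection of this line with $X$. Explicitly,
\begin{equation}\label{E:chord}
P\circ Q=\bigl[\,C(P,Q,Q)\,P-C(P,P,Q)\,Q\,\bigr].
\end{equation}
This is a symmetric morphism from a dense open subset of $X\times X$ to $X$. We reserve the symbol $\circ$ for this operation.

Projection from a point $A$ of $X$ has degree $2$, and so is separable. Therefore a general line through $A$ meets $X$ in three distinct points, and $P\mapsto A\circ P$ is a birational involution of $X$.

The next lemma is classical \cite[App.~B]{CG72}. We give the proof because we need it for an arbitrary line.

\begin{lem}\label{L:double}
There is a finite \'etale $k$-morphism $\pi\colon Y^\circ\to X^\circ$ of degree $2$, where $Y^\circ\subset\aff^n_k$ and $X^\circ\subset X$ are dense open subsets.
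\end{lem}

\begin{proof}
Consider the divisor $Y=\{(e,P): C(e,e,P)=0\}$ in $\ell\times X$. Its fiber over a point $e$ of $\ell$ is $Y_e=X\cap T_eX$. This fiber is geometrically integral, since $\pic(X_{\bar k})$ is generated by the hyperplane class. Hence $Y$ is integral. The fibers of $Y\to X$ are zero loci of binary quadratic forms, so this map is generically finite of degree $2$, and thus generically \'etale. It remains to show that $Y$ is $k$-rational.

The cubic $Y_e$ is singular at $e$. Unless it is a cone with vertex $e$, projection from $e$ shows that it is rational over the residue field of $e$. We want this for the generic point of $\ell$. Being such a cone is a closed condition on $e$, so suppose for a contradiction that it holds for every $e\in\ell(\bar k)$. Then $C(e,w,w)=0$ for all $w\in T_eX$. As $\ell\subset T_eX$, polarization shows that $C(e,e',\cdot)$ is a multiple of $C(e,e,\cdot)$ for all $e,e'\in \ell(\bar k)$.

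Fix two distinct points $e$ and $e'$ of $\ell$. If $C(e,e,\cdot)$ and $C(e',e',\cdot)$ are proportional, then along $\ell$ the differential of $C$ is a binary quadratic form times a fixed linear form. It vanishes somewhere on $\ell$, contrary to the smoothness of $X$. If they are not proportional, then $C(e,e',\cdot)=0$. But then $C(e+e',e,\cdot)=C(e,e,\cdot)$ is not a multiple of $C(e+e',e+e',\cdot)=C(e,e,\cdot)+C(e',e',\cdot)$, which is again a contradiction.
\end{proof}

\subsection{The closure of the rational points}\label{SS:closure}

Let $K$ be an extension of $k$ equipped with a discrete valuation, and let $\hK$ be its completion. Sets of $\hK$-points carry the topology defined by the valuation. We use two standard consequences of the implicit function theorem. First, an \'etale morphism is open on $\hK$-points. Second, if $W$ is a smooth geometrically integral variety over $\hK$, then every nonempty open subset of $W(\hK)$ is Zariski dense in $W$. Thus every $\hK$-point of $W$ is a limit of points lying in any given dense Zariski open subset.

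Let
\[
\cR\subseteq X(\hK)
\]
be the closure of $X(K)$.

\begin{lem}\label{L:open}
The set $\cR$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $P,Q\in\cR$ and $P\circ Q$ is defined, then $P\circ Q\in \cR$.
\item It is both open and closed in $X(\hK)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the continuity of \eqref{E:chord}. For (b), the set $\Omega=\pi(Y^\circ(\hK))$ is nonempty and open. It is contained in $\cR$, because $Y^\circ(K)$ is dense in $Y^\circ(\hK)$. Let $A\in\cR$. Since $\Omega$ is Zariski dense, there is a point $P\in\Omega$ such that the line through $A$ and $P$ meets $X$ in three distinct points $A$, $P$ and $B$. By (a), we have $B\in\cR$. If $A'$ is close enough to $A$, then $P'=B\circ A'$ is defined, lies in $\Omega$, and is distinct from $B$. Hence $A'=B\circ P'$ lies in $\cR$.
\end{proof}

\subsection{Tangent lines}

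A general point of $X(\hK)$ need not lie in $\cR$, but by Lemma~\ref{L:double} it can be approximated over a quadratic extension of $K$. If we approach it from a suitable direction, then the chord joining the approximating point to its conjugate tends to a prescribed tangent line. This leads to the key result.

\begin{pro}\label{P:tangent}
Let $L\not\subset X$ be a line over $\hK$ which meets $X$ in the cycle $2R+A$, with $R,A\in X(\hK)$. Then $A\in\cR$.
\end{pro}

\begin{proof}
Let $u$ and $w$ be linearly independent vectors such that $C(w)$ and $C(u,w,w)$ are not both zero, and set
\[
\Theta(u,w)=\bigl[\,C(w)\,u-3C(u,w,w)\,w\,\bigr]\in\proj(V).
\]
This point depends continuously on $(u,w)$, and it is unchanged when $w$ is rescaled. If the polynomial $C(u+zw)$ is divisible by $z^2-e$ for some scalar $e$, then
\[
C(u+zw)=(z^2-e)\bigl(C(w)\,z+3C(u,w,w)\bigr).
\]
In that case $\Theta(u,w)$ lies on $X$; it is the point of intersection of $X$ with the line through $u$ and $w$ which is residual to the subscheme $z^2=e$.

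The pairs $(R,L)$ consisting of a point of $X$ and a line tangent to $X$ at that point are parametrized by a projective bundle over $X$. Where $L\not\subset X$, the residual point $A$ varies continuously with $(R,L)$. As $\cR$ is closed, we may therefore assume that $R\in X^\circ(\hK)$.

The fiber $\pi^{-1}(R)$ is then isomorphic to $\spec \hK[\delta]/(\delta^2-d)$ for some $d\in\hK^\times$. The squares form an open subgroup of $\hK^\times$, so we may take $d\in K^\times$. Put
\[
E=K[\delta]/(\delta^2-d),\qquad \hE=E\otimes_K\hK.
\]
The algebra $\hE$ is either a complete field or $\hK\times\hK$, and $E$ is dense in it. By construction, the open subset $\pi(Y^\circ(\hE))$ of $X(\hE)$ contains $R$. Since $Y^\circ(E)$ is dense in $Y^\circ(\hE)$, we conclude that
\begin{equation}\label{E:dense}
\text{the closure of $X(E)$ in $X(\hE)$ contains a neighborhood of $R$.}
\end{equation}

Choose a linear form $\lambda$ over $k$ which does not vanish at $R$, and work in the affine chart $\lambda=1$. Let $u_0$ be the vector representing $R$, and let $w_0\in\ker\lambda$ be a direction vector for $L$. Then $A=\Theta(u_0,w_0)$. Since $w_0$ is tangent to the smooth variety $X$ at $R$, there is a convergent power series
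\[
\gamma(z)=u_0+zw_0+\cdots
\]
with coefficients in $V\otimes_k\hK$ which satisfies $C(\gamma(z))=0$ and $\lambda(\gamma(z))=1$. For small $\epsilon\in\hK^\times$, separating the even and odd terms gives
\[
\gamma(\epsilon\delta)=u_\epsilon+\epsilon\delta\, w_\epsilon\in X(\hE),
\]
where $u_\epsilon,w_\epsilon\in V\otimes_k\hK$ tend to $u_0,w_0$ as $\epsilon$ tends to $0$. By \eqref{E:dense}, for each small $\epsilon$ the point $\gamma(\epsilon\delta)$ is a limit of points $u+\delta w\in X(E)$, with $u,w\in V\otimes_kK$. Choosing first $\epsilon$ and then $(u,w)$, we can make $(u,w/\epsilon)$ as close to $(u_0,w_0)$ as we wish.

The polynomial $C(u+zw)\in K[z]$ vanishes at $z=\delta$, so it is divisible by $z^2-d$. Hence $\Theta(u,w)=\Theta(u,w/\epsilon)$ is a $K$-point of $X$, and it can be made arbitrarily close to $A$.
\end{proof}

Because Proposition~\ref{P:tangent} places no condition on $R$, the next lemma places none on the vertices of the triangle.

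\begin{lem}\label{L:triangle}
Let $P,Q,S\in X(\hK)$ be points such that $P\circ Q$, $Q\circ S$ and $P\circ S$ are all defined. If $P\circ Q$ and $Q\circ S$ lie in $\cR$, then so does $P\circ S$.
\end{lem}

\begin{proof}
By Lemma~\ref{L:open}(b), a small perturbation of $(P,Q,S)$ affects neither the hypothesis nor the conclusion. By Bertini's theorem, we may thus assume that the three points span a plane which meets $X$ in a smooth cubic curve $\Gamma$. On $\Gamma$, the operation $\circ$ extends to all pairs of points by using the tangent line when the two points coincide. By Lemma~\ref{L:open}(a) and Proposition~\ref{P:tangent}, the set $\cR\cap\Gamma(\hK)$ is stable under this operation and contains $Q\circ Q$.

Over an algebraic closure, take a flex as the origin of $\Gamma$, so that $M\circ N=-M-N$. Then
\[
\bigl((P\circ Q)\circ(Q\circ S)\bigr)\circ(Q\circ Q)=-(P+2Q+S)+2Q=P\circ S,
\]
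and the left-hand side lies in $\cR$.
\end{proof}

\section{Application to retract rationality}\label{S:retract}

We now take $X$ as in Theorem~\ref{T:main}, so that $C(x,y)=f(x)+g(y)$.

\subsection{Two kinds of automorphisms of order three}

Suppose for the moment that $\omega\in k$. Then $C$ is invariant under
\[
\sigma(x,y)=(\omega x,y).
\]
The orbits of $\sigma$ are collinear. Indeed, if $P=(x,y)$ is a point of $X$ with $f(x)\neq0$, then $C(ax,by)=(a^3-b^3)f(x)$. So the line through $(x,0)$ and $(0,y)$ meets $X$ in three distinct points $P$, $\sigma P$ and $\sigma^2P$, and
\begin{equation}\label{E:sigma}
P\circ\sigma P=\sigma^2P.
\end{equation}
The automorphisms supplied by hypothesis (i) behave differently.

\begin{lem}\label{L:tau}
Let $t\in\GL_r(k)$ preserve $f$ and have minimal polynomial $T^3-1$, and set $\tau(x,y)=(tx,y)$. For all $P$ in a dense Zariski open subset of $X$, the point $P\circ\tau P$ is defined and is distinct from $\tau^2P$, and the line joining these two points meets $X$ in the cycle $2(\tau^2P)+(P\circ\tau P)$.
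\end{lem}

\begin{proof}
Write $V=V_0\oplus V_1\oplus V_2$, where $\tau$ acts on $V_i$ by $\omega^i$. Each $V_i$ is nonzero. Since $C$ is $\tau$-invariant, we have
\[
C(v_0+v_1+v_2)=C_0(v_0)+C_1(v_1)+C_2(v_2)+M(v_0,v_1,v_2),
\]
where the $C_i$ are cubic forms and $M$ is trilinear. No $C_i$ is zero, as otherwise $X$ would be singular along $\proj(V_i)$. The form $C_0$ involves the variables $y_j$, since it contains $g$ as a summand, while $M$ does not involve them. Hence the polynomial
\[
D=C_0C_1C_2\,(27\,C_0C_1C_2+M^3)
\]
is nonzero. It is homogeneous in each $v_i$ separately, and so are its irreducible factors. The irreducible polynomial $C$ is not, so $D$ does not vanish identically on $X$.

Let $P=v_0+v_1+v_2$ be a point of $X$ with $D(P)\neq0$. Then $P$, $\tau P$ and $\tau^2P$ span the same plane as $v_0$, $v_1$ and $v_2$. This plane meets $X$ in the curve
\[
C_0(v_0)\,a^3+C_1(v_1)\,b^3+C_2(v_2)\,c^3+M(v_0,v_1,v_2)\,abc=0,
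\]
which is smooth because $D(P)\neq0$. In particular, no line of the plane lies in $X$. So $A=P\circ\tau P$ is defined, and it is distinct from $R=\tau^2P$ because the orbit is not collinear.

Set $\alpha=C(P,P,\tau P)$ and $\beta=C(P,\tau P,\tau P)$, so that $A=\beta P-\alpha\,\tau P$ by \eqref{E:chord}. The invariance of $C$ gives $C(R,R,P)=\alpha$ and $C(R,R,\tau P)=\beta$. Therefore
\[
C(R,R,A)=\beta\alpha-\alpha\beta=0,
\]
and the line through $R$ and $A$ is tangent to $X$ at $R$.
\end{proof}

\subsection{Construction of the retraction}

\begin{proof}[Proof of Theorem~\ref{T:main}]
In the first two steps we assume that $k=k'$, so that the results of \S\ref{S:approx} apply to $X$. The third step removes this assumption.
\medskip

\noindent\textbf{Step 1: For every discretely valued extension $K$ of $k$, the set $X(K)$ is dense in $X(\hK)$.}
The linear map $\omega t^{-1}$ also preserves $f$ and has minimal polynomial $T^3-1$. Thus Lemma~\ref{L:tau} applies to both
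\[
\tau_1(x,y)=(tx,y)\qquad\text{and}\qquad\tau_2(x,y)=(\omega t^{-1}x,y),
\]
and these satisfy $\tau_2\tau_1=\sigma$.

Let $P=(x,y)\in X(\hK)$, and put $Q=\tau_1P$ and $S=\tau_2Q=\sigma P$. Suppose that $f(x)\neq0$, and that the conclusion of Lemma~\ref{L:tau} holds for $(\tau_1,P)$ and for $(\tau_2,Q)$. These conditions hold on a dense Zariski open subset of $X$, and hence for a dense set of $P\in X(\hK)$. By Proposition~\ref{P:tangent}, both $P\circ Q$ and $Q\circ S$ lie in $\cR$. By Lemma~\ref{L:triangle} and \eqref{E:sigma}, so does
\[
P\circ S=\sigma^2P.
\]
Since $\sigma^2$ is a homeomorphism, the closed set $\cR$ is dense. Thus $\cR=X(\hK)$.
\medskip

\noindent\textbf{Step 2: The retraction exists when $k=k'$.}
Let $\mathcal O$ be the local ring of $\proj^{n+1}_k$ at the generic point of $X$. It is a discrete valuation ring with fraction field $K=k(\proj^{n+1})$ and residue field $k(X)$. Since $X$ is proper, we have $X(K)=X(\mathcal O)$ and $X(\hK)=X(\widehat{\mathcal O})$. The reduction map $X(\widehat{\mathcal O})\to X(k(X))$ has open fibers, and it is surjective by Hensel's lemma. By Step~1, some point $\rho\in X(\mathcal O)$ reduces to the generic point $\eta\in X(k(X))$. Such a point is precisely a rational map $\proj^{n+1}_k\dashrightarrow X$ which is defined at the generic point of $X$ and restricts to the identity of $X$.
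\medskip

\noindent\textbf{Step 3: The retraction exists when $k\neq k'$.}
By Step~2, there is a retraction $\rho'$ over $k'$. Let $\rho''$ be its conjugate under the nontrivial element of $\gal(k'/k)$; this is again a retraction. Conjugation exchanges $\sigma$ and $\sigma^2$. Consider the formula
\[
\rho(p)=\sigma\bigl(\rho'(p)\bigr)\circ\sigma^2\bigl(\rho''(p)\bigr).
\]
By \eqref{E:sigma}, the right-hand side is defined when $p$ is the generic point $\eta$ of $X_{k'}$, where it takes the value $\sigma\eta\circ\sigma^2\eta=\eta$. So $\rho$ is a retraction. It is Galois invariant because $\circ$ is symmetric, and therefore it descends to $k$.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary~\ref{C:examples}]
If $C=f_0+f_1+f_2+g$ is a sum of four forms in disjoint nonempty sets of variables, then hypothesis (i) holds for $f=f_0+f_1+f_2$: let $t$ multiply the variables of $f_i$ by $\omega^i$. This applies to every diagonal cubic. As for (ii), if $C$ is a sum of two forms in disjoint sets of variables, each with a nontrivial zero, then the line joining these two zeros lies in $X$.

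For (a), use the zeros of $x_0^3+x_1^3$ and of $x_2^3+\dots+x_{n+1}^3$ given by $(1,-1)$ and $(1,-1,0,\dots,0)$.

In (b), the field $k'$ is algebraically closed, so $X_{k'}$ contains a line. A ternary summand $f$ of $C$ is nonsingular. Over $k'$ it can therefore be put in Hesse form $a(x_1^3+x_2^3+x_3^3)+b\,x_1x_2x_3$, which is invariant under cyclic permutation of the variables. Now consider an almost diagonal cubic with no ternary summand and with at most three summands. As it has at least five variables, the summands have $(2,2,1)$ or $(2,2,2)$ variables. Nonsingular binary cubic forms are diagonalizable over $k'$, so the sum of two binary summands satisfies (i).

For (c), suppose first that $k$ is finite. There are at least five coefficients and at most three classes modulo cubes, so two of the terms form a binary form with a nontrivial zero. At least three terms remain, and every smooth plane cubic over a finite field has a point. Over $\rat$, every diagonal cubic form in at least seven variables has a nontrivial zero, by a theorem of Baker \cite{Bak89}. So a diagonal cubic in at least fourteen variables contains a line.
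\end{proof}

\begin{rem}
In dimension $3$, over an algebraically closed field, Theorem~\ref{T:main} applies to all smooth cubics
\[
x_1^3+x_2^3+x_1x_2\,m(x_3,x_4)+h(x_3,x_4)+y^3=0,
\]
with $m$ linear and $h$ cubic; take $t=\operatorname{diag}(\omega,\omega^2,1,1)$. Besides the Fermat cubic, this family contains the triple cover of $\proj^3$ branched along the Clebsch cubic surface. None of its members is rational \cite{CG72,Mur73}.
\end{rem}

\subsection{Rational points and cycles}

We first record what the retraction says about rational points.

\begin{cor}\label{C:points}
Let $X/k$ be as in Theorem~\ref{T:main}.
\begin{enumerate}[label=(\alph*)]
\item For every extension $K/k$ and every finite set $\Sigma$ of inequivalent nontrivial absolute values on $K$, the set $X(K)$ is dense in $\prod_{v\in\Sigma}X(K_v)$.
\item There are an open subset $U\subset\aff^{2n+2}_k$ and a $k$-morphism $\Phi\colon U\to X$ such that $U(K)\to X(K)$ is surjective for every infinite field $K$ containing $k$.
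\end{enumerate}
\end{cor}

\begin{proof}
Let $U_0$ be the intersection of the domain of $\rho$ with a standard affine chart of $\proj^{n+1}$. Then $X\cap U_0$ is dense in $X$, and $\rho$ is the identity on it.

For (a), it suffices to approximate local points of $X\cap U_0$. Approximate them by a point of $U_0(K)$, and apply $\rho$.

For (b), put $\Phi(p,q)=\rho(p)\circ\rho(q)$, and let $U\subset U_0\times U_0$ be the open set on which this is defined. Let $A\in X(K)$. Since $K$ is infinite and $\rho$ is dominant, $X(K)$ is Zariski dense in $X_K$. Hence there is a point $P\in X(K)$ such that the line through $A$ and $P$ meets $X$ in three distinct points $A$, $P$ and $B$, with $P$ and $B$ in $U_0$. Then $A=\Phi(P,B)$.
\end{proof}

We close with the torsors mentioned in the introduction. Let $X$ be a smooth cubic threefold over a field $F$ of characteristic zero, and let $\phi\colon\A^2(X_{\bar F})\to\Ab^2_{X/F}(\bar F)$ be its algebraic representative. Given a smooth geometrically connected variety $T/F$, a class $Z\in\chow^2(T\times X)$ and a point $t_0\in T(\bar F)$, the cocycle $\gamma\mapsto\phi(Z_{t_0^\gamma}-Z_{t_0})$ defines a torsor $\Ab^{2,(T,Z)}_{X/F}$ \cite[Thm.~A]{ACMV25}. For our cubics, this torsor is the only obstruction to the existence of a cycle over $F$.

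\begin{cor}\label{C:torsor}
Let $X/k$ be a threefold as in Theorem~\ref{T:main}. Suppose that $k$ has characteristic zero and that $X$ contains a line over $k$; for example, take the Fermat cubic threefold over $\rat$. Then for every extension $F/k$ and every $(T,Z,t_0)$ over $F$ as above, the torsor $\Ab^{2,(T,Z)}_{X_F/F}$ is trivial if and only if $Z_{t_0}$ is algebraically equivalent on $X_{\bar F}$ to a cycle defined over $F$.
\end{cor}

\begin{proof}
The map $\phi$ is an isomorphism \cite[Thm.~1]{BS83}. So the cocycle is a coboundary exactly when $Z_{t_0}$ is algebraically equivalent to a Galois invariant class, and it suffices to show that
\[
N=\coker\bigl(\chow^2(X_F)\to\chow^2(X_{\bar F})^{\gal(\bar F/F)}\bigr)
\]
vanishes. We use the following result of Kahn \cite{Kah96}, in the form given in \cite[\S4]{CT15}. If $X_F$ is smooth, projective and geometrically rationally connected, has an $F$-point, and satisfies $\Br(X_{\bar F})=0$ and $H^3_{\mathrm{nr}}(X_{\bar F},\rat/\integ(2))=0$, then there is a natural exact sequence
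\[
H^3_{\mathrm{nr}}(X_F,\rat/\integ(2))/H^3(F,\rat/\integ(2))\longrightarrow N\longrightarrow H^2\bigl(F,\pic(X_{\bar F})\otimes\bar F^\times\bigr).
\]
The unramified cohomology of a retract rational variety is constant over every extension of the base field \cite{Mer08}. So by Theorem~\ref{T:main} the sequence applies, and its first term vanishes. Restriction to a line $\ell\subset X$ is an isomorphism on Picard groups, whereas $\chow^2(\ell_{\bar F})=0$. The second map is therefore zero, and $N=0$.
\end{proof}

\begin{rem}
The results of \S\ref{S:approx} hold for every smooth cubic of dimension at least $3$ with a line, but by \cite{EGS25} some further hypothesis is needed for retract rationality. We do not know whether every universally $\chow_0$-trivial complex cubic threefold is retract rational, nor whether the Fermat cubic threefold is stably rational.
\end{rem}

\begin{thebibliography}{ACMV25}

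\bibitem[ACMV25]{ACMV25}
J.~D. Achter, S.~Casalaina-Martin, and C.~Vial, \emph{Regular homomorphisms, with a twist}, arXiv preprint, 2025.

\bibitem[Bak89]{Bak89}
R.~C. Baker, \emph{Diagonal cubic equations II}, Acta Arith. \textbf{53} (1989), 217--250.

\bibitem[Ban24]{Ban24}
J.~Banecki, \emph{Retract rational varieties are uniformly retract rational}, arXiv:2411.17892, 2024.

\bibitem[BS83]{BS83}
S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem[BW23]{BW23}
O.~Benoist and O.~Wittenberg, \emph{Intermediate Jacobians and rationality over arbitrary fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{56} (2023), 1029--1084.

\bibitem[CG72]{CG72}
C.~H. Clemens and P.~A. Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. (2) \textbf{95} (1972), 281--356.

\bibitem[CT15]{CT15}
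J.-L. Colliot-Th\'el\`ene, \emph{Descente galoisienne sur le second groupe de Chow: mise au point et applications}, Doc. Math., Extra Vol. Merkurjev (2015), 195--220.

\bibitem[CT17]{CT17}
J.-L. Colliot-Th\'el\`ene, \emph{$\mathrm{CH}_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales}, Algebr. Geom. \textbf{4} (2017), 597--602.

\bibitem[EGS25]{EGS25}
P.~Engel, O.~de~Gaay~Fortman, and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704, 2025.

\bibitem[GX26]{GX26}
T.~Gong and S.~Xu, \emph{Irrationality of the first stabilization of a complex smooth cubic threefold}, arXiv:2609.21642, 2026.

\bibitem[HT21]{HT21}
B.~Hassett and Yu.~Tschinkel, \emph{Rationality of complete intersections of two quadrics over nonclosed fields}, with an appendix by J.-L. Colliot-Th\'el\`ene, Enseign. Math. \textbf{67} (2021), 1--44.

\bibitem[Kah96]{Kah96}
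B.~Kahn, \emph{Applications of weight-two motivic cohomology}, Doc. Math. \textbf{1} (1996), 395--416.

\bibitem[Kol02]{Kol02}
J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002), 467--476.

\bibitem[Man86]{Man86}
Yu.~I. Manin, \emph{Cubic forms: algebra, geometry, arithmetic}, 2nd ed., North-Holland, Amsterdam, 1986.

\bibitem[Mer08]{Mer08}
A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. (2) \textbf{78} (2008), 51--64.

\bibitem[Mur73]{Mur73}
J.~P. Murre, \emph{Reduction of the proof of the non-rationality of a non-singular cubic threefold to a result of Mumford}, Compositio Math. \textbf{27} (1973), 63--82.

\bibitem[Sal84]{Sal84}
D.~J. Saltman, \emph{Retract rational fields and cyclic Galois extensions}, Israel J. Math. \textbf{47} (1984), 165--215.

\bibitem[SD01]{SD01}
P.~Swinnerton-Dyer, \emph{Weak approximation and $R$-equivalence on cubic surfaces}, Rational points on algebraic varieties, Progr. Math., vol. 199, Birkh\"auser, Basel, 2001, pp.~357--404.

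\bibitem[TZ26]{TZ26}
Yu.~Tschinkel and Z.~Zhang, preprint, 2026; cited as reported in \cite[\S1]{GX26}.

\end{thebibliography}

\end{document}
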